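\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{\bf Definition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\calT}{\mathcal T}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calR}{\mathcal R}
\newcommand{\calV}{\mathcal V}
\newcommand{\bd}{\mathbf d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Groups with any prescribed Tarski number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integer $n\ge 4$ is the Tarski number of a $2$-generated group. No integer greater than $6$ was previously known to be the Tarski number of a group. For $n\ge 6$ and any prime $p$, the group can be chosen to be a residually finite $p$-group.
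\end{abstract}
\maketitle

\section{Introduction}

We begin with the notion of a paradoxical decomposition.

\begin{Definition}
A \emph{paradoxical decomposition} of a group $G$ consists of pairwise disjoint subsets $P_1,\dots,P_k,P'_1,\dots,P'_l$ of $G$ and elements $g_1,\dots,g_k,g'_1,\dots,g'_l$ of $G$ such that
$$G=\bigcup_{i=1}^k P_ig_i=\bigcup_{j=1}^l P'_jg'_j.$$
Its \emph{translating sets} are $\{g_1,\dots,g_k\}$ and $\{g'_1,\dots,g'_l\}$.
\end{Definition}

Such a decomposition exists exactly when $G$ is non-amenable \cite{Wa}, and the least value of $k+l$ is then the \emph{Tarski number} $\calT(G)$. One always has $k,l\ge2$. J\'onsson and Dekker showed that the groups with $\calT(G)=4$ are those with a non-abelian free subgroup (see \cite[Theorem 5.8.38]{Sa}).

Ceccherini-Silberstein, Grigorchuk and de la Harpe \cite{CGH} asked which numbers are Tarski numbers, and proved that $\calT(G)\ge6$ for every non-amenable torsion group $G$. Ozawa observed that $\calT(G)\ge m+3$ if all $m$-generated subgroups of $G$ are amenable, and Sapir deduced, using Golod--Shafarevich groups, that Tarski numbers are unbounded \cite{OS}. Ershov, Golan and Sapir \cite{EGS} found groups with Tarski number $6$, and showed that the interval $[n,2n]$ contains a Tarski number for all large $n$. Golan constructed a group with Tarski number $5$ \cite{G1}, and proved that every $n\ge4$ is the Tarski number of a faithful transitive \emph{action} of a free group \cite{G2}. As far as we know, no integer $n\ge7$ has been shown to be the Tarski number of a group. We settle the problem completely. By a $p$-group we mean a group in which the order of every element is a power of $p$.

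\begin{Theorem}\label{main}
Every integer $n\ge4$ is the Tarski number of a $2$-generated group. Moreover, for every $n\ge6$, every prime $p$ and every $m\ge1$ there is a $2$-generated residually finite $p$-group $G$ with $\calT(G)=n$, which has a finite index subgroup all of whose $m$-generated subgroups are finite.
\end{Theorem}

By the bound from \cite{CGH}, the Tarski numbers of torsion groups are therefore precisely the integers $n\ge6$. By Ozawa's observation, for each $n\ge6$ the property of having Tarski number $n$ is not invariant under commensurability, and hence not under quasi-isometry. In \cite{EGS} this was proved for one undetermined value of $n$.

The values $5$ and $6$ were obtained from cost and random spanning forests. Our method is different. In an amenable group, any two finite sets fail Hall's condition for being translating sets, and one can ask how large the smallest witness to this failure is. In Section \ref{sec:solvable} we show that in suitable solvable groups $n-1$ translating elements always have a witness of size at most $2K$, while some $n$ translating elements satisfy Hall's condition, with room to spare, up to a scale much larger than $K$. We do not compute $K$. In Section \ref{sec:lifting} we use Golod's algebras to build extensions in which the small witnesses survive and the large ones disappear. The theorem is deduced in Section \ref{sec:final}.

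\section{Preliminaries}

Groups act on the right and logarithms are to base $2$. Let $S_1,S_2$ be finite subsets of a group $G$ and let $X$ be a $G$-set. A \emph{configuration} in $X$ is a pair $A=(A_1,A_2)$ of finite subsets of $X$. We put
$$|A|=|A_1|+|A_2|,\qquad N(A)=A_1S_1\cup A_2S_2,\qquad \delta(A)=|N(A)|-|A|,$$
call $\delta(A)$ the \emph{surplus} of $A$, and say that $A$ is \emph{deficient} if $\delta(A)<0$. Let $\calB(X)$ be the bipartite graph with left vertices $X\times\{1,2\}$, right vertices $X$, and an edge $(x,i,s)$ joining $(x,i)$ to $xs$ for every $s\in S_i$. A configuration is then a finite set of left vertices and $N(A)$ is its set of neighbors. Hall's theorem gives the following criterion \cite[Lemma 2.5 and Theorem 2.6]{EGS}.

\begin{Lemma}\label{hall}
A group $G$ has a paradoxical decomposition with translating sets $S_1^{-1},S_2^{-1}$ if and only if there is no deficient configuration in $G$.
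\end{Lemma}

The existence of a deficient configuration is unaffected by replacing $S_i$ with $g_iS_i$. Left translations of $G$ preserve surplus. If $S_1$ and $S_2$ lie in a subgroup $H$, the surplus of a configuration in $G$ is the sum of the surpluses of its parts in the left cosets of $H$.

A \emph{weighted configuration} is a triple $(\alpha_1,\alpha_2,\nu)$ of finitely supported functions $X\to\Z_{\ge0}$ with $\alpha_i(x)\le\nu(xs)$ for all $x\in X$, $s\in S_i$. Its surplus is $\|\nu\|-\|\alpha_1\|-\|\alpha_2\|$, where $\|\cdot\|$ is the sum of the values. Its \emph{levels} are the configurations $A^\ell=(\{\alpha_1\ge\ell\},\{\alpha_2\ge\ell\})$, $\ell\ge1$.

\begin{Lemma}\label{levels}
The surplus of a weighted configuration is at least $\sum_\ell\delta(A^\ell)$. In particular, let $\pi\colon X'\to X$ be equivariant, let $A$ be a configuration in $X'$, and put $A_i^\ell=\{x\in X:|A_i\cap\pi^{-1}(x)|\ge\ell\}$. Then $\sum_\ell|A^\ell|=|A|$ and $\sum_\ell\delta(A^\ell)\le\delta(A)$.
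\end{Lemma}

\begin{proof}
We have $N(A^\ell)\sub\{\nu\ge\ell\}$. Sum over $\ell$. For the second claim, count the points of $A_1$, $A_2$ and $N(A)$ in each fiber of $\pi$.
\end{proof}

For a pair $\bd=(d_1,d_2)$ of positive integers let $F_\bd$ be the free group on $a_1,\dots,a_{d_1},b_1,\dots,b_{d_2}$. Whenever $F_\bd$ acts on a set, for instance through a homomorphism to a group, configurations are taken with respect to
$$S_1=\{1,a_1,\dots,a_{d_1}\},\qquad S_2=\{1,b_1,\dots,b_{d_2}\}.$$
In this case $A_1,A_2\sub N(A)$. Note that $\calB(F_\bd)$ is a tree.

\begin{Lemma}\label{lift}
Let $\psi\colon F_\bd\to G$ be a homomorphism, let $V$ be a normal subgroup of $F_\bd$, and let $A$ be a deficient configuration in $F_\bd/V$. There is a subgroup $U\le\psi(V)$, generated by at most $(d_1+d_2+2)|A|$ elements, such that if $U$ is finite then $G$ has a deficient configuration of size at most $|U||A|$.
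\end{Lemma}

\begin{proof}
Let $G^*$ be the image of $F_\bd$ in $G\times F_\bd/V$. The projection $G^*\to F_\bd/V$ has kernel $\psi(V)$. Choose a set-theoretic section $\sigma$ of it, and let $U$ be generated by the elements $\sigma(x)s\sigma(xs)^{-1}$ with $x\in A_i$, $s\in S_i$, $i=1,2$. If $U$ is finite, the configuration $A^*=(U\sigma(A_1),U\sigma(A_2))$ has size $|U||A|$ and $N(A^*)\sub U\sigma(N(A))$. So $A^*$ is deficient. Apply Lemma \ref{levels} to $G^*\to G$.
\end{proof}

The next lemma is a form of the edge-isoperimetric inequality for cubes (compare \cite{Har}).

\begin{Lemma}\label{lists}
Let $W$ be a finite non-empty subset of a product $\prod_\gamma X_\gamma$. One can assign to each point of $W$ a list of at most $\log|W|$ indices so that, whenever two points of $W$ differ in exactly one coordinate $\gamma$, the list of at least one of them contains $\gamma$.
\end{Lemma}

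\begin{proof}
Use induction on $|W|$. If $|W|>1$, split $W$ according to the value of a non-constant coordinate $\gamma$ and choose lists for each part. Add $\gamma$ to the lists of all points outside one largest part. Each of these points lies in a part of size at most $|W|/2$.
\end{proof}

Finally we recall the geometric form of the Magnus embedding (see \cite{MRUV}). Let $R$ be a normal subgroup of a free group $F$ with a fixed basis. A word $w\in F$ traces a path from $1$ in the Cayley graph of $F/R$. Its \emph{flow} $\varphi(w)$ is the corresponding $1$-chain, with coefficients in $\Z$ or in $\Z/p\Z$. We have $\varphi(vw)=\varphi(v)+v\varphi(w)$. Since $R$ is the fundamental group of the Cayley graph, two words have the same flow if and only if they are equal in $F/[R,R]$, respectively in $F/[R,R]R^p$.

\section{Hall's condition in solvable groups}\label{sec:solvable}

Fix $n\ge6$ and a prime $p$. For an integer $c\ge3$ and a free group $F$ with derived series $F^{(j)}$, put
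$$\bar Q(F)=F/F^{(c)},\qquad Q(F)=F/F^{(c+1)}(F^{(c)})^p.$$
Let $K(\bd)$ be the least size of a non-empty configuration $A$ in $Q(F_\bd)$ with $\delta(A)\le0$. It exists because $Q(F_\bd)$ is amenable. Put
$$K=\max\{K(\bd):d_1+d_2=n-3\},\qquad h=\log K.$$

\begin{Lemma}\label{small}
We have $K\to\infty$ as $c\to\infty$. For every $\bd$ with $d_1+d_2=n-3$, the group $Q(F_\bd)$ has a deficient configuration of size at most $2K$.
\end{Lemma}

\begin{proof}
Let $A$ be a configuration of size $K(\bd)$ with $\delta(A)\le0$. The subgraph of $\calB(Q(F_\bd))$ on $A$ and $N(A)$ has at least $2|A|$ edges and at most $2|A|$ vertices, so it contains a cycle. Hence $F_\bd^{(c)}$ contains a non-trivial word of length at most $2|A|$. The first claim follows since $\bigcap_cF_\bd^{(c)}=1$.

For the second we use the familiar intersection argument for atoms (compare \cite{Ham}). Choose $i$, a point $y\in A_i$ and $s\in S_i\setminus\{1\}$, and put $A'=ysy^{-1}A$. As $s$ has infinite order, $A'\ne A$. Then $|N(A)\cap N(A')|>|A\cap A'|$. If $A\cap A'$ is non-empty this follows from the minimality of $A$, and otherwise from $ys\in N(A)\cap N(A')$. Therefore $\delta(A\cup A')<\delta(A)+\delta(A')\le0$.
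\end{proof}

The main result of the section says that one more translating element changes the picture.

\begin{Proposition}\label{gap}
If $c$ is large enough, there is a pair $\bd^+$ with sum $n-2$ such that every configuration $A$ in $Q(F_{\bd^+})$ with $|A|\le2^{\sqrt h}K$ has surplus at least $h^{-1/3}|A|$.
\end{Proposition}

Choose $\bd$ with $d_1+d_2=n-3$ and $K(\bd)=K$. By symmetry, and since $n\ge6$, we may assume that $d_1\ge2$. Let $\bd^+=(d_1,d_2+1)$ and denote the new generator by $t$. Write
$$F=F_{\bd^+},\quad Q=Q(F),\quad \bar Q=\bar Q(F),\quad H=Q(F_\bd),\quad \bar H=\bar Q(F_\bd).$$
The retraction killing $t$ shows that $H\le Q$ and $\bar H\le\bar Q$. We denote the map $Q\to\bar Q$ by $y\mapsto\bar y$, and a \emph{fiber} will mean a fiber of this map. The \emph{height} of an element is its exponent sum in $t$. In this section $S_1,S_2,N,\delta$ refer to $\bd$, while $N^+$ and $\delta^+$ refer to $S_1$ and $S_2\cup\{t\}$. We assume throughout that $c$ is large in terms of $n$ and $p$, and put
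$$\eps=(\log h)^{-2},\qquad\theta=h^{-1/6}.$$

Part (2) of the next lemma is a weak isoperimetric estimate of the kind obtained by Erschler \cite{Ers}.

\begin{Lemma}\label{facts}
\begin{enumerate}
\item A product $x_0tx_1t\cdots tx_g\in Q$ with all $x_i\in H$ determines $x_0,\dots,x_g$. The same holds for $\bar H$ and $\bar Q$.
\item If $T$ is a subset of $Q$ or of $\bar Q$ with $|T|\le K^2$, then $|TS_1|\ge(1+\eps)|T|$. Hence every finite set $Y\supseteq TS_1$ satisfies $|Y|-|T|\ge\frac\eps2|Y|$.
\item Every configuration $A$ in $\bar Q$ with $|A|\le h^{3/4}$ has $\delta(A)\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Use flows modulo $p$ over $\bar Q$ for $Q$, and integral flows over $F/F^{(c-1)}$ for $\bar Q$. The restriction of the flow of the product to the edges with both ends at height $i$ is the translate of $\varphi(x_i)$ by $x_0t\cdots x_{i-1}t$. So the $x_i$ are determined successively.

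(2) By Lemma \ref{levels} it suffices to treat non-empty sets $T\sub F/F'''$. Fix a word $z\in F''\setminus F'''$ in $a_1,a_2$, and let $r=\lceil\log(9h)\rceil$. The $2^r$ positive words $w$ of length $r$ in $a_1,a_2$ have distinct flows over $F/F'$, so they are distinct in $F/F''$. The flow of $wzw^{-1}$ over $F/F''$ is $w\varphi(z)$, and $\Z[F/F'']$ has no zero divisors because $F/F''$ is right-orderable. Thus the elements $wzw^{-1}$ form a basis $z_1,\dots,z_{2^r}$ of a free abelian subgroup $Z$ of $F/F'''$. Their lengths are at most $1/(2\eps)$.

Suppose that $|TS_1|<(1+\eps)|T|$. Then $|Ta_i^{\pm1}\setminus T|\le\eps|T|$, so $|Tz_j\setminus T|\le|T|/2$ for all $j$. Hence there are at least $2^{r-1}|T|>4h|T|$ pairs $(x,j)$ with $x,xz_j\in T$. But Lemma \ref{lists}, applied in each left coset of $Z$, bounds the number of such pairs by $2|T|\log|T|\le4h|T|$.

(3) Otherwise $\bar H$ has a deficient configuration of size at most $h^{3/4}$. The kernel of $H\to\bar H$ is an elementary abelian $p$-group. So Lemma \ref{lift} gives a deficient configuration in $H$ of size at most $h^{3/4}p^{nh^{3/4}}<K$, which is impossible.
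\end{proof}

Next we show that a configuration of small size and small surplus is spread over many fibers.

\begin{Lemma}\label{spread}
Let $A$ be a configuration in $H$, and let $N(A)\sub Y\sub H$, where $0<|Y|<K^{1/(2n)}$ and $|Y|-|A|\le\theta|Y|$. Then every fiber contains at most $4\theta^{1/n}|Y|$ points of $Y$.
\end{Lemma}

\begin{proof}
Let $w$ be the largest number of points of $Y$ in a fiber, and let $B$ be the abelian kernel of $H\to\bar H$. There are $k=n-1$ pairs $e=(i,s)$ with $s\in S_i$. For each of them let $u_e$ be the largest number of points of $Y\setminus A_is$ in a fiber. Choose $q_e\in H$ so that $U_e=B\cap q_e(Y\setminus A_is)$ has $u_e$ elements, and put $W_e=B\cap q_eY\supseteq U_e$. Let $\mu_e$ be the convolution of the indicator functions $\one_{W_{e'}}$ over all $e'\ne e$. Then $\|\mu_e\|\le w^{k-1}$, and
$$\Pi_e=(\mu_e*\one_{q_eA_1},\ \mu_e*\one_{q_eA_2},\ \mu_e*\one_{q_eY})$$
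is a weighted configuration of surplus at most $w^{k-1}\theta|Y|$.

The supports of the first two components of all the $\Pi_e$ have total size at most $2k|Y|^k<K$. By Lemma \ref{levels}, any weighted configuration whose first two components vanish outside these supports has non-negative surplus. The pointwise minimum and maximum of two weighted configurations are weighted configurations, with the same total surplus as the original two. By induction, the pointwise minimum $(\alpha_1,\alpha_2,\nu)$ of all the $\Pi_e$ has surplus at most $kw^{k-1}\theta|Y|$.

Since $B$ is abelian, the third components of all the $\Pi_e$ agree on $B$ with the convolution of all the $\one_{W_e}$. Let $\omega$ be the convolution of all the $\one_{U_e}$. For $y\in B$ and $e=(i,s)$ we get
$$\alpha_i(ys^{-1})\le(\mu_e*\one_{q_eA_is})(y)=\nu(y)-(\mu_e*\one_{U_e})(y)\le\nu(y)-\omega(y).$$
So $(\alpha_1,\alpha_2,\nu-\omega)$ is a weighted configuration, and its surplus is non-negative. Hence $\prod_eu_e=\|\omega\|\le kw^{k-1}\theta|Y|$.

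Choose $e=(i,s)$ for which $u=u_e$ satisfies $u^k\le kw^{k-1}\theta|Y|$, and choose $s'\in S_i\setminus\{s\}$. Right multiplication by $s^{-1}s'$ maps $A_is$ into $Y$. Thus, if the fiber over $x$ has $v$ points of $Y$, the fiber over $xs^{-1}s'$ has at least $v-u$. As $s^{-1}s'$ has infinite order in $\bar H$, we get $|Y|\ge\sum_{j\ge0}\max(w-ju,0)$, and so $w^2\le2u|Y|$. Raising this to the power $k$ gives $w^n\le k2^k\theta|Y|^n\le4^n\theta|Y|^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Suppose that $|A|\le2^{\sqrt h}K$ and $\delta^+(A)<\theta^2|A|$. Put $Y=N^+(A)$. A \emph{slice} is a left coset $C$ of $H$ which meets $Y$. For a slice $C$ put
$$Y_C=Y\cap C,\qquad A_C=(A_1\cap C,A_2\cap C),\qquad\delta_C=|Y_C|-|A_C|.$$
Then $N(A_C)\sub Y_C$ and $\sum_C\delta_C=\delta^+(A)$. Let $\Sigma=\sum_C\max(\delta_C,1)$. The number of slices is at most $\Sigma$. All flows below are taken modulo $p$ over $\bar Q$, so they determine elements of $Q$.

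\smallskip
\emph{Step 1: $\Sigma\le8\theta^2|A|/\eps$.}
Call a slice $C$ \emph{critical} if $\delta_C\le0$. Then $A_C$ is non-empty and $\delta(A_C)\le0$, so $|A_C|\ge K$. Hence the number $J$ of critical slices satisfies $J\le|A|/K\le2^{\sqrt h}$.

For a critical slice $C$ of height $j$, let $\sigma(C)$ be the restriction of $\varphi(y)$ to the edges terminating at height greater than $j$. It does not depend on $y\in C$. Regard $\sigma(C)$ as a point of a product indexed by the left cosets $\gamma$ of $\bar H$, the $\gamma$-coordinate being its restriction to the edges terminating in $\gamma$. Apply Lemma \ref{lists} to these points, and put
$$E_C=\{x\in\bar C: xt\bar H\text{ is on the list of }\sigma(C)\},\qquad Z_C=\{y\in A_2\cap C:\bar y\notin E_C\},$$
where $\bar C$ is the image of $C$ in $\bar Q$. By Lemma \ref{facts}(1), distinct points $x\in\bar C$ give distinct cosets $xt\bar H$. So $|E_C|\le\sqrt h$.

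Suppose that $y\ne y'$ lie in critical slices $C,C'$ and $ytH=y'tH$. Then $y'=ytxt^{-1}$ with $x\in H$. The chain $\varphi(y')-\varphi(y)$ is non-zero and is supported on edges terminating in $\gamma=\bar yt\bar H=\bar y't\bar H$. So $\sigma(C)$ and $\sigma(C')$ differ exactly in the coordinate $\gamma$, and therefore $y\notin Z_C$ or $y'\notin Z_{C'}$. Thus $y\mapsto ytH$ maps $\bigcup Z_C$ injectively to the set of slices, and $\sum|Z_C|\le\Sigma$.

Now fix a critical slice $C$, and let $A^\ell$ be the levels of $A_C$ over $\bar Q$, as in Lemma \ref{levels}. If $\delta(A^\ell)<0$, then $|N(A^\ell)|\ge\max(|A_2^\ell|,\frac12h^{3/4})$ by Lemma \ref{facts}(3). By Lemma \ref{facts}(2),
\begin{align*}
-\delta(A^\ell)&\le|A_2^\ell|-\tfrac\eps2|N(A^\ell)|\\
&\le(1-\tfrac\eps4)|A_2^\ell|-\tfrac\eps8h^{3/4}\le(1-\tfrac\eps4)|A_2^\ell\setminus E_C|.
\end{align*}
The resulting bound is trivially true also when $\delta(A^\ell)\ge0$. Summing over $\ell$ gives $-\delta_C\le-\delta(A_C)\le(1-\frac\eps4)|Z_C|$. Consequently
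$$\delta^+(A)=\Sigma-J+\sum_{C\text{ critical}}\delta_C\ge\tfrac\eps4\Sigma-J.$$
Since $J\le|A|/K\le\theta^2|A|$, Step 1 follows.

\smallskip
\emph{Step 2: a random ascending path.}
Call a slice $C$ \emph{tight} if $\delta_C\le\theta|Y_C|$. The other slices contain at most $\Sigma/\theta$ points of $Y$ in total. By Lemma \ref{facts}(2), a tight slice satisfies
\begin{equation}\label{dense}
|A_2\cap C|=|Y_C|-|A_1\cap C|-\delta_C\ge\tfrac\eps4|Y_C|.
\end{equation}
Similarly $|A_2|\ge\frac\eps2|Y|-\theta^2|A|\ge\frac\eps8|A|$.

For $y\in A_2$ of height $j$, let $\rho(y)$ be the restriction of $\varphi(yt)$ to the edges originating at height at most $j$. Regard it as a point of a product whose $\gamma$-coordinate is the restriction to the edges originating in the coset $\gamma$. Lemma \ref{lists} gives these points lists of size at most $\log|A_2|\le2h$. Call $y$ \emph{exceptional} if $\bar y\bar H$ is not on the list of $\rho(y)$. If $y\ne y'$ are points of $A_2$ in the same slice, then $\varphi(y't)-\varphi(yt)$ is non-zero and is supported on edges originating in $\bar y\bar H$. So $\rho(y)$ and $\rho(y')$ differ exactly in this coordinate. Hence each slice has at most one exceptional point.

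Call $y\in A_2$ a \emph{stop} if it is exceptional or if the slice $ytH$ is not tight. By Step 1 the number of stops is at most
$$\Sigma+\Sigma/\theta\le128\,\theta\eps^{-2}|A_2|.$$
Choose $y_0\in A_2$ uniformly at random. Given $y_{i-1}$, halt if it is a stop, and otherwise choose $y_i$ uniformly in $A_2\cap y_{i-1}tH$. At most $|Y_C|$ points $y\in A_2$ have $yt\in C$. So by \eqref{dense} and induction, $y_i$ takes any given value with probability at most $(4/\eps)^i/|A_2|$.

Put $g=18n$. The probability of halting before $y_g$ is chosen is at most $128g(4/\eps)^g\theta\eps^{-2}$, which tends to $0$ as $c\to\infty$. Call a possible outcome $(y_0,\dots,y_g)$ a \emph{route}. It has probability
\begin{equation}\label{route}
\frac1{|A_2|}\prod_{i=1}^g\frac1{|A_2\cap y_iH|},
\end{equation}
and the slices of $y_1,\dots,y_g$ are tight. We have shown that the total probability of all routes tends to $1$.

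\smallskip
\emph{Step 3: the total probability of all routes tends to $0$.}
Call a slice $C$ \emph{large} if $|Y_C|\ge K^{1/(2n)}$. Consider first the routes in which at least $6n$ of $y_1,\dots,y_g$ lie in large slices. By \eqref{dense}, each has probability at most $(4/\eps)^{6n}K^{-3}/|A_2|$. By Lemma \ref{facts}(1), a route is determined by $y_0$ and $y_g$. As $|A_2|\le K^2$, these routes have total probability at most $(4/\eps)^{6n}/K$.

For every other route there is a set $I\sub\{1,\dots,g\}$ of size $12n$ such that $y_iH$ is not large for $i\in I$. Fix $I$ and $y_g$. Then the height $j$ of $y_0$ is known. The path from $y_0t$ to $y_g$ uses only edges originating above height $j$. So $\rho(y_0)$ is a restriction of $\varphi(y_g)$, and is known as well. Since $y_0$ is not exceptional, there are at most $2h$ possibilities for $\bar y_0\bar H$. By Lemma \ref{facts}(1) for $\bar Q$, each of them determines $\bar y_0,\dots,\bar y_{g-1}$. Fix one of them.

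Given $y_i$ in a slice $C$, the point $y_{i-1}t$ lies in $Y_C$ and in a prescribed fiber. Thus there are at most $|Y_C|$ possibilities for $y_{i-1}$. If $i\in I$, there are at most $4\theta^{1/n}|Y_C|$, by Lemma \ref{spread} after a left translation. Sum \eqref{route} over $y_0$, then over $y_1$, and so on up to $y_{g-1}$. By \eqref{dense} the result is at most $(4/\eps)^g(4\theta^{1/n})^{12n}/|A_2|$. Summing over $\bar y_0\bar H$, $y_g$ and $I$, and using $\theta^{12}=h^{-2}$, we obtain a total probability of at most
$$2h\cdot2^g(4/\eps)^g\,4^{12n}h^{-2}.$$
Both bounds tend to $0$ as $c\to\infty$, contradicting Step 2.
\end{proof}

\section{Extensions by Golod groups}\label{sec:lifting}

Let $\calF_M$ be the class of residually finite $p$-groups in which every $M$-generated subgroup is finite. It is closed under taking subgroups and finite direct products. The following lemma combines Golod's construction \cite{Go} with a ping-pong on leading terms, reminiscent of the one used for elementary matrices in \cite{Sh}.

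\begin{Lemma}\label{golod}
Let $M\ge1$ and let $E$ be a finite set. There are a group $\Gamma\in\calF_M$, elements $g_e\in\Gamma$ for $e\in E$, a non-empty $\Gamma$-set $\Omega$, and sets $L(\xi)\sub E$ of size at most $9M$ for $\xi\in\Omega$, such that
$$e\in L(\xi)\cup L(\xi g_e)\qquad\text{for all }\xi\in\Omega,\ e\in E.$$
\end{Lemma}

\begin{proof}
Put $m=4M+1$ and identify $E$ with a subset of a finite field of characteristic $p$. Over this field there is an infinite-dimensional graded algebra $\calR=\bigoplus_{j\ge0}\calR_j$, generated by elements $x_0,\dots,x_{m-1}$ of degree $1$, in which any $m-1$ elements of $\calR_+=\bigoplus_{j>0}\calR_j$ generate a nilpotent subalgebra \cite{Go}.

We recall the reason. Fix $\tau$ with $1/m<\tau<1/(m-1)$, and enumerate the $(m-1)$-tuples of elements of the free algebra without constant term. For the $i$-th tuple, take as relators all homogeneous components of all products of $l_i$ of its entries. These contribute at most $((m-1)\tau)^{l_i}/(1-\tau)$ to the sum of $\tau^{\deg f}$ over all relators $f$. If the $l_i$ grow fast enough, this sum is less than $m\tau-1$. The quotient is then infinite-dimensional by the Golod--Shafarevich inequality (see \cite[\S2.1]{Er}).

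Let $\Gamma=1+\mathrm{Mat}_2(\calR_+)$. The entries of any $M$ matrices over $\calR_+$ generate a finite nilpotent algebra. So $\Gamma$ is a $p$-group whose $M$-generated subgroups are finite. Reduction modulo the ideals $\bigoplus_{j\ge l}\calR_j$ shows that it is residually finite.

Let $V$ be the quotient of $\calR$ by the graded right ideal of all $v$ such that $v\calR_j=0$ for some $j$. The image of $1$ in $V$ is non-zero, and no non-zero element of $V$ is killed by all the $x_j$. Let $\Omega=V^2\setminus\{0\}$, and put
$$f_e=\sum_{j=0}^{m-1}e^jx_j,\qquad z_e=\begin{pmatrix}-e^m&1\\-e^{2m}&e^m\end{pmatrix}f_e,\qquad g_e=1+z_e.$$
Note that $z_e^2=0$. For $\xi\in\Omega$ with top homogeneous component $(v,w)$, let $L(\xi)=\{e\in E:(v,w)z_e=0\}$. The elements of $L(\xi)$ are roots of the polynomial
$$\sum_{j=0}^{m-1}\lambda^j\,vx_j+\sum_{j=0}^{m-1}\lambda^{m+j}\,wx_j$$
in $\lambda$, which is non-zero. So $|L(\xi)|\le2m-1\le9M$. If $e\notin L(\xi)$, the top component of $\xi g_e$ is $(v,w)z_e$. It is killed by $z_e$, so $e\in L(\xi g_e)$.
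\end{proof}

\begin{Proposition}\label{extension}
Let $d_1+d_2+2=n$, $M\ge1$, $\eta>0$ and $r=\lceil2n/\eta\rceil$. Let $R$ be a finite index normal subgroup of $F_\bd$. Assume that every configuration $A$ in $P=F_\bd/R$ with $|A|\le9Mn^{2r+4}$ satisfies $\delta(A)\ge\eta|A|$. Then $F_\bd$ has a normal subgroup $W\le R$ such that $R/W\in\calF_M$ and $F_\bd/W$ has no deficient configuration.
\end{Proposition}

\begin{proof}
Let $E$ be the edge set of $\calB(P)$, a graph with all degrees at most $n$. Call two edges \emph{close} if their right ends are at distance at most $r$. Each edge is close to at most $q=n^{r+2}$ edges, itself included. So we can split $E$ into classes $E_1,\dots,E_q$, none of which contains two distinct close edges.

Take $\Gamma,g_e,\Omega,L$ from Lemma \ref{golod}. Let $\hat\Gamma$ and $\hat\Omega$ be the direct powers of $\Gamma$ and $\Omega$ indexed by the subsets $I\sub E$. Let $\hat g_e\in\hat\Gamma$ have $I$-coordinate $g_e$ if $e\in I$, and $1$ otherwise. For $\xi=(\xi_I)\in\hat\Omega$ put $B_0=\emptyset$ and, for $j=1,\dots,q$,
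\begin{align*}
I_j&=\{e\in E_j: e\text{ is close to no edge of }B_{j-1}\},\\
B_j&=B_{j-1}\cup\big(I_j\cap L(\xi_{I_j})\big).
\end{align*}
The set $B(\xi)=B_q$ has at most $9Mq$ elements and contains no two distinct close edges. We claim that
\begin{equation}\label{dichotomy}
\begin{gathered}
\text{if }e\notin B(\xi)\cup B(\xi\hat g_e),\text{ then }B(\xi\hat g_e)=B(\xi)\\
\text{and }e\text{ is close to an edge of }B(\xi).
\end{gathered}
\end{equation}
Indeed, let $e\in E_j$. The points $\xi$ and $\xi\hat g_e$ agree in every coordinate $I$ with $e\notin I$, so they have the same $B_{j-1}$ and $I_j$. If $e\in I_j$, Lemma \ref{golod} puts $e$ in $B(\xi)$ or in $B(\xi\hat g_e)$. Hence $e\notin I_j$. Thus $e$ is close to an edge of $B_{j-1}$, and the two recursions agree to the end.

For each set $B$ of the form $B(\xi)$, let $Z_B$ be the set of right ends of the edges in $B$, and let $T_B$ be the set of left ends of the edges close to an edge of $B$. Then $|T_B|\le9Mq^2=9Mn^{2r+4}$. We show that $T_B$ can be matched into $P\setminus Z_B$. By Hall's theorem it suffices to prove that $z=|N(T)\cap Z_B|$ is at most $\delta(T)$ for every non-empty $T\sub T_B$ for which the graph on $T$ and $N(T)$ is connected. If $z\le1$, this holds because $\delta(T)>0$. If $z\ge2$, consider the balls of radius $\lfloor r/2\rfloor$ in this graph around the $z$ points. They are disjoint and each has more than $r/2$ vertices. The graph has at most $n|T|$ vertices, so $z\le2n|T|/r\le\eta|T|\le\delta(T)$. Fix such a matching for each $B$.

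The wreath product $\hat\Gamma\wr P$ acts on $X=\hat\Omega\times P$. For $s\in S_i$ let $\tilde s_i$ be its element acting by
$$(\xi,x)\mapsto(\xi\hat g_{(x,i,s)},xs),$$
and let $\tilde S_i=\{\tilde s_i:s\in S_i\}$. With respect to $\tilde S_1,\tilde S_2$, an edge $e$ of $\calB(P)$ from $u$ to $x$ lifts to the edges of $\calB(X)$ from $(\xi,u)$ to $(\xi\hat g_e,x)$. We construct a matching of all the left vertices of $\calB(X)$. Call a right vertex $(\zeta,x)$ \emph{reserved} if $x\in Z_{B(\zeta)}$. In that case $x$ lies on exactly one edge of $B(\zeta)$.

Let $(\xi,u)$ be a left vertex. If some edge $e$ at $u$ belongs to $B(\xi\hat g_e)$, match $(\xi,u)$ along the lift of one such edge. Its partner is reserved, and the partner determines first $e$ and then $\xi$.

Otherwise put $B=B(\xi)$. By \eqref{dichotomy}, each edge at $u$ lies in $B$ or is close to an edge of $B$. So $u\in T_B$. Let $e$ be the edge at $u$ in the matching chosen for $B$, and match $(\xi,u)$ along the lift of $e$. The right end of $e$ is not in $Z_B$, so $e\notin B$, and $B(\xi\hat g_e)=B$ by \eqref{dichotomy}. Hence the partner is not reserved, and it determines in turn $B$, $e$ and $\xi$.

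Distinct left vertices thus have distinct partners, and $X$ has no deficient configuration. Define $\psi\colon F_\bd\to\hat\Gamma\wr P$ by $\psi(s)=\tilde1_i^{-1}\tilde s_i$ for $s\in S_i$, and let $W=\ker\psi$. The composition of $\psi$ with the projection to $P$ is the quotient map. So $W\le R$, and $R/W$ embeds in a finite direct power of $\Gamma$. Since $\psi(S_i)$ is a left translate of $\tilde S_i$, the $F_\bd$-set $X$ has no deficient configuration. By Lemma \ref{levels}, applied to an orbit map, neither has $F_\bd/W$.
\end{proof}

\section{Groups with any prescribed Tarski number}\label{sec:final}

Let $\Phi=\la a,b\ra$ be free of rank $2$. The next lemma provides a finite quotient to which Proposition \ref{extension} applies, and also reduces the number of generators to two. The use of widely spaced exponents is in the spirit of \cite{BNNN}. We use the following consequence of the Kurosh subgroup theorem: if $F$ is a free factor of a group $\Phi^*$ and $R\le\Phi^*$, then $F\cap R$ is a free factor of $R$.

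\begin{Lemma}\label{two}
Let $F$ be a free group with basis $x_1,\dots,x_k$, and let $c\ge3$ and $l\ge1$ be integers. There are normal subgroups $R\le\Phi^*$ of $\Phi$, and an embedding of $F$ as a free factor of $\Phi^*$, such that
\begin{enumerate}
\item $\Phi/R$ is a finite $p$-group and a quotient of $Q(\Phi)$;
\item every word of length at most $l$ in $F$ which lies in $R$ is trivial in $Q(F)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi\colon\Phi\to\Z$ be the exponent sum in $a$. Choose a power $q\ge k$ of $p$ and put $\Phi^*=\chi^{-1}(q\Z)$. This group is free on $a^q$ and the elements $a^{j-1}ba^{1-j}$, $1\le j\le q$. The elements
$$x_j=a^{q(2l+1)^j}\cdot a^{j-1}ba^{1-j},\qquad1\le j\le k,$$
are part of a basis of $\Phi^*$, and we identify $F$ with their span. The map $F/F'\to\Z$ induced by $\chi$ is injective on the ball of radius $l$ in the Cayley graph of $F/F'$. Let $D\le F'$ be the fundamental group of this ball. Since the ball embeds in the Schreier graph of $F\cap\ker\chi$, the group $D$ is a free factor of $F\cap\ker\chi$, and hence of $\ker\chi$.

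For a group $G$ put $\calV(G)=G^{(c)}(G^{(c-1)})^p$, so that $Q(F)=F/\calV(F')$. Suppose that $w\in F$ has length at most $l$ and is trivial in $Q(\Phi)$. Then $w\in\calV(\Phi')\sub\calV(\ker\chi)$. In particular $\chi(w)=0$, so $w\in D$. Applying a retraction $\ker\chi\to D$ gives $w\in\calV(D)\sub\calV(F')$. Thus $w$ is trivial in $Q(F)$.

It remains to check that $Q(\Phi)$ is residually a finite $p$-group. For then some $R$ satisfying (1) avoids the finitely many words of length at most $l$ which are non-trivial in $Q(F)$, and we may intersect it with $\Phi^*$. The free solvable group $\bar Q(\Phi)$ is residually a finite $p$-group \cite{Gr}. Given $w\ne1$ in $Q(\Phi)$, choose a finite $p$-quotient $\Phi/R_1$ of $\bar Q(\Phi)$ into which the path of $w$ embeds. The flow of $w$ modulo $p$ stays non-zero. So $w$ survives in the finite $p$-group $\Phi/[R_1,R_1]R_1^p$, which is a quotient of $Q(\Phi)$.
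\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n\ge6$. Take $c$ large, and let $K$, $h$ and $\bd^+$ be as in Section \ref{sec:solvable}. Put
$$F=F_{\bd^+},\qquad M=2nK,\qquad\eta=h^{-1/3},\qquad r=\lceil2n/\eta\rceil.$$
Since $K\to\infty$ and $r=O(h^{1/3})$, we may assume that $M\ge m$ and that $K_1=9Mn^{2r+4}$ is at most $2^{\sqrt h}K$. Apply Lemma \ref{two} with $l=4K_1+1$, and put $P=F/(F\cap R)$.

Let $A$ be a configuration in $P$ with $|A|\le K_1$ such that the graph on $A$ and $N(A)$ is connected. The fundamental group of this graph is generated by loops of length at most $4|A|+1$. By Lemma \ref{two}(2) their labels are trivial in $Q(F)$, so the graph lifts isomorphically to $\calB(Q(F))$. By Proposition \ref{gap}, the surplus of $A$ is at least $\eta|A|$. Summing over components, we get the same bound for every configuration in $P$ of size at most $K_1$. Proposition \ref{extension} now gives a normal subgroup $W\le F\cap R$ of $F$ such that $(F\cap R)/W\in\calF_M$ and $F/W$ has no deficient configuration.

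The group $F\cap R$ is a free factor of $R$. Let $W_1$ be the kernel of a retraction $R\to F\cap R$ followed by the map onto $(F\cap R)/W$. Let $W_2$ be the intersection of the finitely many conjugates of $W_1$ in $\Phi$, and define
$$G=\Phi/W_2.$$
The normal subgroup $G_0=R/W_2$ embeds in a finite direct power of $(F\cap R)/W$, so $G_0\in\calF_M$. The quotient $G/G_0$ is a finite $p$-group. Hence $G$ is a $2$-generated residually finite $p$-group, and all $m$-generated subgroups of $G_0$ are finite.

Since $F\cap W_2\le W$, the image of $F$ in $G$ maps onto $F/W$. By Lemma \ref{levels} this image has no deficient configuration, and therefore neither has $G$. By Lemma \ref{hall}, $\calT(G)\le n$.

Suppose that $\calT(G)\le n-1$. By Lemma \ref{hall} there are sets $T_1,T_2\sub G$ with $|T_i|\ge2$ and $|T_1|+|T_2|\le n-1$, with respect to which $G$ has no deficient configuration. We may assume that $1\in T_1\cap T_2$. Choose $\bd$ with $d_1+d_2=n-3$ and a homomorphism $\psi\colon F_\bd\to G$ with $\psi(S_i)=T_i$. By Lemma \ref{two}(1), $\psi$ maps the kernel of $F_\bd\to Q(F_\bd)$ into $G_0$. By Lemma \ref{small}, $Q(F_\bd)$ has a deficient configuration of size at most $2K$. The corresponding subgroup $U\le G_0$ of Lemma \ref{lift} has at most $2nK=M$ generators, so it is finite. Thus $G$ has a deficient configuration with respect to $T_1,T_2$, a contradiction. Hence $\calT(G)=n$.

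Finally, $\calT(\Phi)=4$. For $n=5$, let $G_5$ be a $3$-generated group with Tarski number $5$, as constructed in \cite{G1}. It has no non-abelian free subgroups. A subgroup of index $2$ in $\Phi$ is free of rank $3$, so it maps onto $G_5$. Let $W$ be the intersection of the conjugates of the kernel in $\Phi$. Then $\Phi/W$ has a subgroup of index $2$ which maps onto $G_5$ and embeds in $G_5\times G_5$. As above, the first property gives $\calT(\Phi/W)\le5$. The second shows that $\Phi/W$ has no non-abelian free subgroups. By the theorem of J\'onsson and Dekker, $\calT(\Phi/W)=5$.
\end{proof}

\end{document}
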